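\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathcal F}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Diffusively coupled tent maps]{A phase transition for diffusively coupled tent maps: quarantine on a lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a lattice of expanding interval maps on $\Z^d$, $d\ge1$, with the usual symmetric nearest neighbour diffusive coupling of strength $\ep$. The local map is a tent map that leaks into an invariant interval of width $w$, on which it is again a tent map. We prove that for small $w$ the lattice has a phase transition, and locate it at $\ep=(4d\lambda_c+o(1))w^2$, where $\lambda_c$ is the critical value of the contact process. Below this value turbulence dies out exponentially fast. Above it, for $\ep$ of order $w^2$, turbulence persists and there are two mutually singular invariant measures with absolutely continuous marginals, although every finite system is eventually absorbed.
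\end{abstract}

\maketitle

\section{Introduction}

A coupled map lattice consists of copies of a chaotic map, one at each site of $\Z^d$, which interact after every iteration. It has a phase transition if its long term statistics change with the coupling in a way that is possible only in infinite volume. Bunimovich and Sinai \cite{BS} began the rigorous study of these systems, and expected such transitions to occur. For very weak coupling there is a general theory giving a single phase; see \cite{KL} and references therein.

The standard interaction is diffusive: each site is averaged with its nearest neighbours. For this coupling, transitions have been observed numerically for decades. Pomeau \cite{Pomeau} proposed that the spreading of turbulence into a laminar state should behave like directed percolation. Chat\'e and Manneville \cite{CM} introduced a lattice of leaky tent maps to test this proposal; see also \cite{GS}. Transitions of Ising type were found by Miller and Huse \cite{MH}, and a formal reduction of coupled tent maps to a spin system appears in \cite{SJK}.

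The rigorous examples are of a different kind. Those of Keller, K\"unzle and Nowicki \cite{KKN} are bifurcations which are already visible in finite systems. Gielis and MacKay \cite{GM} and de Maere \cite{dM} use discontinuous couplings designed to reproduce the automata of Toom and Stavskaya. The closest result is due to Bardet and Keller \cite{BK}. Their coupling is linear, but acts on $\Z^2$ through the north and east neighbours only, again in order to imitate Toom's rule. To our knowledge, no infinite volume transition has been proved for a uniformly expanding lattice with symmetric diffusive coupling.

The main obstacle is that a contour argument needs joint estimates for arbitrarily many sites, while diffusive coupling destroys both Markov partitions and product structure. Limit theorems for metastable maps, such as \cite{DW,GTP,MV}, concern finitely many metastable states and do not supply such estimates.

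In this work we take the tent map of Chat\'e and Manneville and replace its laminar branch, which is the identity, by a small tent map. The resulting lattice is uniformly expanding. We show that it has a phase transition in every dimension, including dimension one, and we identify the critical coupling to leading order. The answer agrees with Pomeau's proposal, in that the coarse grained dynamics converges to the contact process. We also prove that the lifetime of turbulence on a torus changes from at most logarithmic to at least exponential in its side, a phenomenon of the kind reported in \cite{CK}.

The main idea comes from Gonz\'alez-Tokman and Quas \cite{GTQ}. They study a pair of leaky tent maps by putting leaked mass in \emph{quarantine} until expansion has reduced its variation, so that the remaining, almost flat, density determines the rates of leakage. On an infinite lattice some site leaks at every step, so the quarantine has to be local. We write the law of the system as a mixture of uniform measures on boxes, and give each side of a box a weighted variation. A site is in quarantine while this quantity is large. It contracts on average and spreads only weakly to other sites. Given the box, the sites are exactly independent, and this yields the joint estimates. The subdivision into boxes is in the spirit of Chernov's growth lemmas \cite{Chernov}. The last step uses the block method of Bramson and Durrett \cite{BD} and a construction from Lipschitz percolation \cite{DDGHS}.

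\section{Notation and main results}

For $0<w<\frac12$, put $r=2(1+w)$, $W_1=[0,1)$ and $W_0=[1,1+w]$, and define
\begin{equation}\label{eq:f}
f(x)=\begin{cases} r\min(x,1-x), & x\in W_1,\\ 1+|2(x-1)-w|, & x\in W_0.\end{cases}
\end{equation}
We call $W_1$ the \emph{turbulent} well and $W_0$ the \emph{laminar} well. The endpoints of a well are its \emph{edges}, and its midpoint is its \emph{fold}.

The set of sites is $\Z^d$ or the torus $(\Z/M\Z)^d$, with graph distance $|i-j|$. We write $j\sim i$ for neighbours. The dynamics is $x(t+1)=Tx(t)$, where $T=A\circ f$, the map $f$ acts in each coordinate, and
$$
(Ay)_i=(1-\ep)y_i+\frac{\ep}{2d}\sum_{j\sim i}y_j .
$$
Let $S_i(t)=1$ if $x_i(t)\in W_1$, and $S_i(t)=0$ otherwise. A laminar site with laminar neighbours stays laminar, so the state $S\equiv0$ is absorbing. For a configuration $s$ of zeros and ones, $\PP_s$ denotes the law under which the $x_i(0)$ are independent and uniform on $W_{s_i}$. We write $\PP_{\mathbf 1}$ when $s\equiv1$, and set
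$$
\lambda=\frac{\ep}{4dw^2}.
$$

In the contact process on $\Z^d$, an infected site recovers at rate $1$ and infects each neighbour at rate $\lambda$. Its critical value is denoted by $\lambda_c\in(0,\infty)$. Our main result is as follows.

\begin{thm}\label{mainthm}
Let $d\ge1$ and let $\mathcal K\subset[0,\infty)\setminus\{\lambda_c\}$ be compact. There are $w_0,c,C,M_0>0$ such that \textup{(a)} and \textup{(b)} hold whenever $w<w_0$, $\lambda\in\mathcal K$ and $M\ge M_0$.
\begin{enumerate}[\upshape(a)]
\item If $\lambda<\lambda_c$, then $\PP_s(S_i(t)=1)\le Ce^{-cwt}$ for all $s,i,t$, both on $\Z^d$ and on the torus.
\item If $\lambda>\lambda_c$, then $\inf_t\PP_{\mathbf 1}(S_0(t)=1)>0$ on $\Z^d$. On the torus absorption occurs almost surely, but under $\PP_{\mathbf 1}$ it occurs before time $e^{cM}$ with probability at most $e^{-cM}$.
\end{enumerate}
Furthermore, for fixed $\lambda\ge0$ and $s$, the finite dimensional distributions of $(S(\lfloor t/w\rfloor))_{t\ge0}$ on $\Z^d$ converge, as $w\to0$, to those of the contact process started from $s$.
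\end{thm}

\begin{rmk}
For $d=1$ the threshold is $\ep\approx\lambda_c(r-2)^2$. By \textup{(a)}, absorption on the torus below the threshold takes time $O(w^{-1}\log M)$ with high probability. In Section~\ref{s:measures} we restate the transition in terms of invariant measures.

The theorem locates the transition in a window of width $o(w^2)$. It does not give a single critical value at fixed $w$, nor critical exponents. Expansion on $W_0$ is used throughout, so the original model of \cite{CM} is not covered.
\end{rmk}

\subsection{Connection with the contact process}\label{s:CP}
Let $v_i\in[-\frac12,\frac12]$ be the signed distance from $x_i$ to the fold of its well, divided by the length of the well. Then $f(x_i)=(1+w)(1-2|v_i|)$ on $W_1$, and $f(x_i)=1+2w|v_i|$ on $W_0$. Hence, for bounded $\lambda$, site $i$ changes well in the next step exactly when
\begin{equation}\label{eq:flip}
|v_i|<\begin{cases} \frac w2+O(w^2), & S_i=1,\\ 2\lambda w\sum_{j\sim i}S_j|v_j|+O(w^2), & S_i=0.\end{cases}
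\end{equation}

Drop the error terms, and replace the $v_i$ at step $t$ by independent variables $V_{i,t}$, uniform on $[-\frac12,\frac12)$. We call the resulting process \emph{the automaton}. In it, a $1$ flips with probability $w$, and a $0$ flips with probability $\lambda w\sum_{j\sim i}S_j$. A flip at $(i,t)$ requires $|V_{i,t}|\le\beta w$, where $\beta=\frac12+2d\lambda$. Such points $(i,t)$ are called \emph{marks}. On a fixed finite set, with zeros outside, the transition matrix is therefore $I+wG+O(w^2)$, where $G$ generates the contact process on that set. So the automaton on that set converges to the contact process on the time scale $1/w$, locally uniformly in $\lambda$.

We use the following facts about the contact process $\xi_t$, in its graphical construction \cite{BG90,BG91,DG,Liggett}.
\begin{enumerate}[(CP1)]
\item If $\lambda<\lambda_c$, the process started from one site is alive at time $t$ with probability at most $Ce^{-ct}$.
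\item If $\lambda>\lambda_c$, the process started from $q$ sites dies out with probability at most $e^{-cq}$. There is $\gamma>0$ such that, almost surely on survival, $\xi^{\{0\}}_t$ agrees with $\xi_t^{\Z^d}$ on $[-\gamma t,\gamma t]^d$ for all large $t$. The law of $\xi_t^{\Z^d}$ dominates the upper invariant measure, which is ergodic under translations and has positive density.
\end{enumerate}

\section{Proof of the main theorem}
Fix $\Lambda\ge1$ with $\ep\le\Lambda w^2$, and let $w$ be sufficiently small. Constants may depend on $d$ and $\Lambda$, but never on $M$. We work on the torus. Since $x_i(t)$ depends only on the initial coordinates within distance $t$ of $i$, statements on $\Z^d$ follow by taking $M$ large. Null sets are ignored.

\subsection{Construction of an invariant family of boxes}\label{s:boxes}
Put $\kappa=w^{15/8}$. A box $B=\prod_iI_i$ is \emph{admissible} if
\begin{enumerate}[(B1)]
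\item each $I_i$ is an interval contained in one well;
\item $\kappa|I_j|\le|I_i|$ whenever $j\sim i$.
\end{enumerate}
Products of wells are admissible. Expanding $A^{-1}$ in a Neumann series gives $|A^{-1}_{ij}|\le2(2\ep)^{|i-j|}$. As $\ep/\kappa\le\Lambda w^{1/8}$, condition (B2) implies
\begin{equation}\label{eq:Ainv}
\sum_j|A^{-1}_{ij}|\,|I_j|\le3|I_i|.
\end{equation}

Let $B$ be admissible and $L_i=|I_i|$. Let $x$ be uniform on $B$, $y=f(x)$ and $x'=Ay$. We construct an admissible box $B'$ containing $x'$.

Let $J_i$ be the image under $f$ of the part of $I_i$ on the same side of the fold as $x_i$. Let $\bar y_i$ be the value of $f$ at the midpoint of $I_i$, so that $J_i$ lies within $2L_i$ of $\bar y_i$. Define
$$
g_i(u)=(1-\ep)u+\frac\ep{2d}\sum_{j\sim i}\bar y_j,\qquad \sigma_i=10\Lambda w^2\max_{j\sim i}L_j .
$$
These depend only on $B$. For $u\in[0,1+w]$ we have
\begin{equation}\label{eq:sigma}
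\begin{gathered}
\sigma_i\le10\Lambda\min(w^2,w^{1/8}L_i),\\
|x_i'-g_i(y_i)|\le\sigma_i,\qquad |g_i(u)-u|\le2\Lambda w^2 .
\end{gathered}
\end{equation}

Divide the line into cells by the grid $1+\sigma_i\Z$. The \emph{core} at $i$ is the union of the cells that lie in $g_i(J_i)$ at distance at least $\sigma_i$ from its endpoints. If $x_i'$ is in the core, let $Q_i$ be the part of the core on the same side of the point $1$ as $x'_i$. Otherwise, let $Q_i$ be the cell containing $x_i'$. Starting from $Q=\prod_iQ_i$, apply the following rules for as long as possible, resolving choices by a fixed ordering.
\begin{enumerate}[(R1)]
\item If $\kappa|Q_j|>|Q_i|$ for some $j\sim i$, replace $Q_j$ by its half containing $x_j'$.
\item If (R1) does not apply, and $(A^{-1}\zeta)_i\notin J_i$ for some site $i$ and some $\zeta\in Q$, replace $Q_i$ by its half containing $x'_i$.
\end{enumerate}
The final box is $B'=\prod_i I_i'$. To estimate its sides, let
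$$
\delta_i=\dist\big(g_i(y_i),\{1\}\cup\partial g_i(J_i)\big),\qquad
\Delta_j=\min_i\,(2\kappa)^{-\max(|i-j|,1)}\delta_i .
$$
Given $B$, the number $\delta_i$ is a function of $x_i$ alone. There are at most two branches, each with three points to avoid, so $\PP(\delta_i\le u)\le Cu/L_i$. Consequently
\begin{equation}\label{eq:moment}
\EE\big[(L_i/\delta_i)^{2/3};\ \delta_i\le u\big]\le C\min(1,u/L_i)^{1/3}.
\end{equation}

\begin{lem}\label{lem:boxes}
The procedure stops, $B'$ is admissible, and given $B'$ the point $x'$ is uniform on $B'$. For each $j$, either $|I_j'|\ge\Delta_j/100$, or both of the following hold.
\begin{enumerate}[\upshape(i)]
\item $|I_j'|\ge\delta_j/100$.
\item If $\delta_j>100\sigma_j$, then $I_j'$ is the initial side $Q_j$. This side is determined by $B$ and $x_j$. It is obtained from the component $G$ of $g_j(J_j)\setminus\{1\}$ containing $g_j(y_j)$ by removing at most $2\sigma_j$ from each end, and $|Q_j|\ge0.98|G|$.
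\end{enumerate}
\end{lem}

\begin{proof}
We first show that (R2) never applies to a side contained in the core. Every initial side $Q_j$ lies within $2\sigma_j$ of $g_j(J_j)$, hence within $3L_j$ of $g_j(\bar y_j)=(A\bar y)_j$. For $\zeta\in Q$ and $\eta=A^{-1}\zeta$, \eqref{eq:Ainv} gives $|\eta_j-\bar y_j|\le9L_j$ for all $j$. Therefore
$$
|\zeta_i-g_i(\eta_i)|\le9\ep\max_{j\sim i}L_j\le\sigma_i .
$$
If $\zeta_i$ is in the core, it follows that $\eta_i\in J_i$.

If $\delta_j>100\sigma_j$, then \eqref{eq:sigma} places $x_j'$ in the core, on the same side of $1$ as $g_j(y_j)$. As $|G|\ge2\delta_j$, the initial side is as described in (ii). Otherwise its length is at least $\sigma_j$. In both cases it has length at least $\delta_j/100$.

When (R2) applies at $i$, the box $Q$ satisfies (B2). Applying \eqref{eq:Ainv} to $Q$ gives $\delta_i\le\dist(y_i,\partial J_i)\le3|Q_i|$, so the new side has length at least $\delta_i/6$.

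Let $\Delta^0_j=\min_i(2\kappa)^{-|i-j|}\delta_i$. We claim that $|Q_j|\ge\Delta_j^0/100$ at every stage. This holds initially, and is preserved by (R2). After an application of (R1) to the pair $j\sim i$,
$$
|Q_j|>\frac{|Q_i|}{2\kappa}\ge\frac{\Delta_i^0}{200\kappa}\ge\frac{\Delta_j}{100}\ge\frac{\Delta_j^0}{100}.
$$
This proves the claim, so the procedure stops. If the last bisection at $j$ was by (R1), then $|I'_j|\ge\Delta_j/100$. In every other case (i) and (ii) hold.

The final box satisfies (B2), lies in $P=A(\prod_iJ_i)$, and has no side with the point $1$ in its interior. So it is admissible. Given the intervals $J_i$, the point $x'$ is uniform on $P$. All points of a final box lead to the same sequence of bisections, so the final boxes partition $P$. Hence $x'$ is conditionally uniform on $B'$.
\end{proof}

Start with $B(0)=\prod_iW_{s_i}$ and iterate. Given $B(0),\dots,B(t)$, the point $x(t)$ is uniform on $B(t)$. Thus $(B(t))$ is a Markov chain, and it determines $(S(t))$. We may realise this chain by drawing a \emph{fresh} uniform point $x\in B(t)$ at each step, and we do so from now on.

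To draw the point, we use the variables $V_{i,t}$ of \S\ref{s:CP}. Let $c_i$ be the fold if $I_i$ contains it, and the midpoint of $I_i$ otherwise. Choose $x_i\in I_i$ with
$$
(x_i-c_i)/L_i\equiv V_{i,t}\pmod 1 .
$$
Let $\FF_t$ be generated by the variables $V_{i,u}$ with $u<t$.

\subsection{Estimation of the quarantine}\label{s:quarantine}
Put $a=10^4\Lambda$. For an interval $I$ with endpoints $e_1,e_2$ in a well $W$ of length $\ell$, define
$$
Z(I)=\frac{\ell^{1/4}}{|I|}\big(\psi(e_1)+\psi(e_2)\big),\qquad
\psi(e)=\big(\dist(e,\partial W)+aw^2\big)^{3/4}.
$$
This is a weighted variation of the density $\mathbf 1_I/|I|$, in which jumps near the edges count for little. We have
\begin{equation}\label{eq:Zlength}
w^{7/4}/|I|\le Z(I)\le2/|I| .
\end{equation}
If $|I|\ge u$ and $I$ contains a point within $h$ of an edge, then
\begin{equation}\label{eq:Zedge}
Z(I)\le2\ell^{1/4}(h+aw^2+u)^{3/4}/u,
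\end{equation}
since the right side decreases with $u$.

The \emph{hole} $H\subset W$ is the set of points within $aw\ell$ of the fold. Suppose $x_i\notin H$. By \eqref{eq:f} and \eqref{eq:sigma}, both $g_i(y_i)$ and $x_i'$ lie in the same well as $x_i$. Moreover, $g_i(y_i)$ is more than $100\sigma_i$ away from $1$ and from the image of the fold under $g_i\circ f$. If $I$ meets $H$ and $|I|<\ell/2$, then one of its endpoints is at least $\ell/5$ from both edges. Hence
\begin{equation}\label{eq:central}
I\cap H\neq\emptyset\quad\Longrightarrow\quad |I|\ge\ell/2\ \text{ or }\ \ell/|I|\le CZ(I).
\end{equation}

Set
$$
Z_i^*=\max\big(Z(I_i),w^{2/3}\big),\qquad N_i=\big(Z_i^*/w^{2/3}\big)^{2/3}\ge1 .
$$
We regard site $i$ as being in quarantine while $N_i>1$. Since $Z(W)=O(w^{3/4})$, initially $N_i=1$ for all $i$. Let $\chi_{ii}=0.95$, and $\chi_{ij}=w^{|i-j|/20}$ for $j\ne i$. For small $w$ we have $\sum_j\chi_{ij}\le0.96$.

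\begin{lem}\label{lem:drift}
There are $Y_{ij}\ge0$, depending only on $B$ and $x_i$, such that $\EE[Y_{ij}\mid B]\le\chi_{ij}$ and the values $N_j'$ for the box $B'$ satisfy
$$
N_j'\le\max\Big(1,\ \max_iY_{ij}N_i\Big).
$$
In particular, $\EE N_j(t)\le25$ for all $j$ and $t$.
\end{lem}

\begin{proof}
Fix a site and drop its index, writing $Z=Z(I)$. We construct a function $\Xi$ of $B$ and of the coordinate $x$ at this site, such that $Z(I')\le\Xi$ whenever (i) and (ii) of Lemma~\ref{lem:boxes} hold, and
\begin{equation}\label{eq:Xi}
\EE\,\Xi^{2/3}\le0.93\,(Z^*)^{2/3}.
\end{equation}
We use the fact that, for an endpoint $e$ of $I$, the point $f(e)$ lies within $r\dist(e,\partial W)$ of an edge of $W$.

\emph{Case 1: $x\notin H$ and $\delta>100\sigma$.} Let $\Xi=Z(Q)$, where $Q\subset G$ is the initial side. There is at most one possible $G$ for each branch, and it occurs with probability at most $|G|/(2(1-\ep)L)$.

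Each end of $G$ is of one of two kinds. It may be $g(f(e))$ for an endpoint $e$ of $I$, and each $e$ arises at most once. The weight $\psi$ of the corresponding end of $Q$ is then at most $r^{3/4}\psi(e)$, because the displacements $2\sigma$ and $2\Lambda w^2$ add up to less than $aw^2$. Otherwise it is $1$, or the image of the laminar fold. Then $I$ meets $H$, and the weight is $O(w^{3/2})$. Summing over $G$,
$$
\EE[\Xi;\text{Case 1}]\le\frac{r^{3/4}}{2(1-\ep)\,0.98}\,Z+Cw^{3/4}\,\frac{\ell}{L}\,\mathbf 1_{\{I\cap H\ne\emptyset\}} .
$$
The last term is $o(Z^*)$ by \eqref{eq:central}, and $2^{-1/4}/0.98<0.86$. So the total is at most $0.87Z^*$. By Jensen's inequality, this case contributes at most $0.92(Z^*)^{2/3}$ to \eqref{eq:Xi}.

\emph{Case 2: $x\notin H$ and $\delta\le100\sigma$.} Now $x'$ is in $W$, within $101\sigma$ of $g(f(e))$ for an endpoint $e$ of $I$. By \eqref{eq:Zedge} with $u=\delta/100$,
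$$
Z(I')\le C\ell^{1/4}\psi(e)/\delta\le CZL/\delta=:\Xi .
$$
By \eqref{eq:sigma} and \eqref{eq:moment}, the contribution is at most $Cw^{1/24}Z^{2/3}$.

\emph{Case 3: $x\in H$.} This case contains all leaked mass. The point $x'$ is within $Cw\ell$ of $1$, which is an edge of both wells, and $\delta\le Cw\ell$. By \eqref{eq:Zedge} we may take $\Xi=C(w\ell)^{3/4}/\delta$. Using \eqref{eq:moment} and $\ell\ge w$, the contribution is at most
$$
Cw^{1/3}(\ell/L)^{2/3}\min(1,w\ell/L)^{1/3}.
$$
By \eqref{eq:central}, this is at most $Cw^{2/3}$ or at most $Cw^{1/3}Z^{2/3}$. Both are $o((Z^*)^{2/3})$, since $(Z^*)^{2/3}\ge w^{4/9}$. This proves \eqref{eq:Xi}.

It remains to treat the alternative $|I_j'|\ge\Delta_j/100$. Write $n_{ij}=\max(|i-j|,1)$. By \eqref{eq:Zlength} and the choice of $\kappa$,
$$
Z(I_j')\le200\max_i\frac{(2\kappa)^{n_{ij}}}{\delta_i}\le200\max_i\,(2w^{1/8})^{n_{ij}}\frac{L_i}{\delta_i}\,Z_i^* .
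$$
So we may take
$$
Y_{ij}=\Big(200(2w^{1/8})^{n_{ij}}L_i/\delta_i\Big)^{2/3}+\mathbf 1_{\{i=j\}}\,(\Xi_i/Z_i^*)^{2/3}.
$$
The bounds on the means follow from \eqref{eq:moment} and \eqref{eq:Xi}. Finally, $\max_j\EE N_j(t+1)\le1+0.96\max_j\EE N_j(t)$.
\end{proof}

\subsection{Comparison with the automaton}
There is an \emph{error} at $(i,t)$ if $S_i(t+1)$ differs from the value obtained by applying the rule of the automaton to $S(t)$. Given $\FF_t$, this event depends only on the $V_{j,t}$ with $|j-i|\le1$.

\begin{lem}\label{lem:error}
$\displaystyle\PP(\text{error at }(i,t)\mid\FF_t)\le C_0w^{10/9}\max_{|j-i|\le1}N_j(t)$.
\end{lem}

\begin{proof}
Let $\bar Z=\max_{|j-i|\le1}Z_j^*$. It suffices to bound the probability by $Cw\bar Z$, because $\min(1,w\bar Z)\le(w\bar Z)^{2/3}=w^{10/9}\max_{|j-i|\le1} N_j$.

Suppose first that $\bar Z\le\frac1{10}$. For $|j-i|\le1$, each endpoint of $I_j$ is then within $\ell\bar Z$ of an edge, where $\ell$ is the length of its well. They cannot be near the same edge, as that would give $Z(I_j)\ge(\ell/L_j)^{1/4}\ge1$. So $I_j$ contains the fold, and $L_j=\ell(1-O(\bar Z))$. It follows that
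\begin{equation}\label{eq:Vv}
|V_{j,t}|=|v_j|\,(1+O(\bar Z)).
\end{equation}
(Reduction modulo $1$ only affects points where both sides are $\frac12-O(\bar Z)$.) Given the variables at the neighbours of $i$, \eqref{eq:flip} and \eqref{eq:Vv} show that an error confines $|V_{i,t}|$ to an interval of length $O(w\bar Z)$.

If $\bar Z>\frac1{10}$, we bound the two flip probabilities separately. The automaton flips with probability $O(w)$. A true flip requires $x_i\in H$, which has probability at most $Cw(1+\bar Z)$ by \eqref{eq:central}.
\end{proof}

To compare the two processes on a space-time window $U\times[t_1,t_2)$, run the automaton on $U$, with zeros outside, from the configuration $S(t_1)|_U$. Call this the \emph{local automaton}. A \emph{chain} is a sequence of marks at strictly increasing times and successively adjacent sites.

Suppose the window contains no error, and count the sites outside $U$ as sites of disagreement. A site of $U$ can begin to disagree only at a mark, and only when a neighbour disagrees. So every disagreement is the end of a chain starting next to the complement of $U$. The probability that a chain of $\nu$ marks in the window ends at a given site is at most
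\begin{equation}\label{eq:chain}
\big(4d\beta w(t_2-t_1)\big)^\nu/\nu!\,.
\end{equation}
A bound of the same form holds for infection paths of the contact process.

By Lemmas~\ref{lem:drift} and \ref{lem:error}, a window with $U$ fixed and $t_2-t_1=O(1/w)$ contains an error with probability $O(w^{1/9})$. Letting $w\to0$, and then enlarging $U$, proves the last assertion of Theorem~\ref{mainthm}.

\subsection{Estimation of the bad blocks}
By compactness, it suffices to prove (a) and (b) for $\lambda$ in some neighbourhood of a given $\lambda_*\ne\lambda_c$.

Let $D,k,q$ be integers and $\Theta>0$, all to be chosen independently of $w$, and put $\tau=\lfloor\Theta/w\rfloor$. Cut $\Z/M\Z$ into $n_0=\lfloor M/D\rfloor$ arcs, with lengths between $D$ and $2D$. Their products are \emph{tiles} $U_z$, indexed by $z\in(\Z/n_0\Z)^d$. The \emph{block} $(z,n)$ is $U_z\times[n\tau,(n+1)\tau)$. Distances between tiles, and between blocks, are taken in the sup metric on their indices. Let $\hat U_z$ be the union of the tiles within distance $k$ of $U_z$. We take $M_0$ so large that $n_0>2k+10$. A tile is \emph{occupied} if it contains at least $q$ turbulent sites. Let $\mathbf e$ be the first coordinate vector.
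\begin{itemize}
\item If $\lambda_*<\lambda_c$, a block $(z,n)$ with $n\ge1$ is \emph{bad} if it contains a point with $S_i(t)=1$. Its window is $\hat U_z\times[(n-1)\tau,(n+1)\tau)$.
\item If $\lambda_*>\lambda_c$, the block is \emph{bad} if $U_z$ is occupied at time $n\tau$, but one of $U_{z-\mathbf e},U_z,U_{z+\mathbf e}$ is not occupied at time $(n+1)\tau$. Its window is $\hat U_z\times[n\tau,(n+1)\tau)$.
\end{itemize}
A block \emph{fails} if it is bad for the local automaton on its window, or if a chain in the window runs from a site next to the complement of $\hat U_z$ to a tile within distance $1$ of $U_z$. A bad block either fails or has an error in its window.

\begin{lem}\label{lem:fail}
There is $k$ with the following property. For every $p'>0$ one can choose $q,D,\Theta$ such that, for small $w$ and $\lambda$ near $\lambda_*$, each block fails with probability at most $p'$, conditionally on the past at the start of its window.
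\end{lem}

\begin{proof}
Take $\Theta=D$ if $\lambda_*<\lambda_c$, and $\Theta=4D/\gamma$ otherwise. A chain causing failure has at least $(k-1)D$ marks. Fix $k$ large compared with $\Theta/D$. By \eqref{eq:chain}, the probability of such a chain tends to $0$ as $D\to\infty$, uniformly in $w$.

By \S\ref{s:CP}, it remains to consider the contact process on $\hat U_z$ with parameter $\lambda_*$. If $\lambda_*<\lambda_c$, it is alive at time $\Theta$ with probability at most $C|\hat U_z|e^{-cD}$, which tends to $0$.

If $\lambda_*>\lambda_c$, take $q$ infected sites in $U_z$, and first consider the process on $\Z^d$. For large $q$, one of these sites survives with probability at least $1-p'/2$. Now let $D\to\infty$. By (CP2), apart from an event of vanishing probability, the process from each surviving site agrees at time $\Theta$ with $\xi_\Theta^{\Z^d}$ on the three tiles, and these tiles are all occupied. Restricting to $\hat U_z$ changes this with vanishing probability, by the bound on infection paths.
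\end{proof}

Errors at distant places are dependent, because a long quarantine affects many sites. We therefore record the region responsible for each error.

A \emph{history} for $(i,t)$ is a sequence $\pi=(j_u)_{t_0\le u\le t}$ with $0\le t_0\le t$ and $|j_t-i|\le1$. Put
$$
Y(\pi)=\prod_{u=t_0}^{t-1}Y_{j_uj_{u+1}}(u),\qquad\chi(\pi)=\prod_{u=t_0}^{t-1}\chi_{j_uj_{u+1}},
$$
where $Y_{ij}(u)$ is the variable of Lemma~\ref{lem:drift} at step $u$. The \emph{support} of $(i,t,\pi)$ consists of the points $(j_u,u)$, together with the points $(j,t)$ for $|j-i|\le1$. Let $\mathcal E(i,t,\pi)$ be the event that there is an error at $(i,t)$ and $\max_{|j-i|\le1}N_j(t)\le Y(\pi)$. Follow the maximum in Lemma~\ref{lem:drift} backwards until $N=1$, which happens at time $0$ at the latest. This shows that every error belongs to some $\mathcal E(i,t,\pi)$.

Let $R_0=k+2$. Say that a block $b$ carries a \emph{defect of radius} $R\ge R_0$ in either of the following cases.
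\begin{itemize}
\item $R=R_0$ and $b$ fails.
\item $\mathcal E(i,t,\pi)$ occurs for some $(i,t)$ in the window of $b$, and $R$ is the least integer $R\ge R_0$ for which the support is covered by the blocks within distance $R$ of $b$.
\end{itemize}
The \emph{cube} of the defect is the set of blocks within distance $R$ of $b$. Every bad block carries a defect.

\begin{lem}\label{lem:defects}
Let $p>0$, and apply Lemma~\ref{lem:fail} with $p'=p^{R_0}/2$. For small $w$ the following holds. If blocks $b_1,\dots,b_m$ and radii $R_1,\dots,R_m$ have disjoint cubes, then all the corresponding defects occur with probability at most $p^{R_1+\dots+R_m}$.
\end{lem}

\begin{proof}
For each $b_l$, specify either failure or a triple $(i,t,\pi)$. We associate with this choice a non-negative supermartingale, whose final value is the indicator of the specified event.

For failure, it equals $p'$ up to the start of the window, and afterwards it is the conditional probability of failure. For a triple, it starts at $C_0w^{10/9}\chi(\pi)$. At each step $u$ with $t_0\le u<t$ it is multiplied by $Y_{j_uj_{u+1}}(u)/\chi_{j_uj_{u+1}}$, and at step $t$ it is replaced by the indicator of $\mathcal E(i,t,\pi)$. These are supermartingales by Lemmas~\ref{lem:drift}, \ref{lem:error} and \ref{lem:fail}.

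Given $\FF_u$, the update of the $l$-th process at step $u$ uses only variables $V_{j,u}$ from the $l$-th cube. The updates are thus conditionally independent, and the product of the $m$ processes is a supermartingale. So the probability of all the specified events is at most the product of the initial values.

We now sum the initial values for one block and one radius $R$. For small $w$,
$$
1.01\sum_j\chi_{ij}w^{-|i-j|/40}\le0.98,\qquad 1.01^{-\tau}\le w^{1/40}.
$$
A history of radius $R$ either travels a distance at least $R-R_0$, or lasts at least $(R-R_0)\tau$ steps. Hence, for given $(i,t)$, the sum of $\chi(\pi)$ over these histories is at most $Cw^{(R-R_0)/40}$. The window has $O(1/w)$ points. So the triples contribute $O(w^{1/9+(R-R_0)/40})$, which for small $w$ is at most $p^R/2$ for every $R\ge R_0$. Adding $p'$ when $R=R_0$ gives the result.
\end{proof}

A \emph{path} is a finite sequence of blocks, each at distance $1$ from the previous one. Put $h_0=\lfloor n_0/4\rfloor$. The \emph{strip} is the set of blocks $(z\mathbf e,n)$ with $-1\le z\le h_0$.

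\begin{lem}\label{lem:paths}
If $p$ is small enough, depending only on $d$, then for each block $b$ and each $h\ge1$, each of the following events has probability at most $2^{-h}$.
\begin{enumerate}[\upshape(i)]
\item Some path of bad blocks ends at $b$ and starts at distance at least $h$ from $b$.
\item Some path in the strip ends at $b$ and increases $z$ by at least $h$ in total, and each of its steps enters a bad block or lowers $z$ by one.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a defect for each bad block on the path. By the Vitali covering argument, there is a subfamily with disjoint cubes whose triples cover these blocks.

Traverse the path backwards from $b$. If the current block lies in one of the tripled cubes, jump to the earliest block of the path in that cube, and then take one step back if possible. Otherwise the current block is not bad, and we take one step back. Call steps of the latter kind \emph{free}. Each cube is used at most once, and a cube of radius $R$ accounts for a displacement of at most $6R+1\le7R$.

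Let $\rho$ be the sum of the radii used. In case (i) there are no free steps, so $h\le7\rho$. In case (ii) each free step of the path lowers $z$, so $h$ plus the number of free steps is at most $7\rho$. In both cases, the centres of the cubes used lie on a path from $b$ of length at most $14\rho$. Hence there are at most $C_d^{\rho}$ possibilities for the centres and radii. By Lemma~\ref{lem:defects}, the probability is at most $\sum_{\rho\ge h/7}(C_dp)^\rho$. This is at most $2^{-h}$ if $C_dp\le2^{-8}$.
\end{proof}

\subsection{Extinction and survival}
Suppose $\lambda_*<\lambda_c$. If $S_i(t)=1$, then $S_j(t-1)=1$ for some $j$ with $|j-i|\le1$. Following turbulent sites back to time $\tau$ gives a path of bad blocks from level $1$ to level $\lfloor t/\tau\rfloor$. By Lemma~\ref{lem:paths}(i),
$$
\PP_s(S_i(t)=1)\le4\cdot2^{-t/\tau},
$$
which proves (a).

Now suppose $\lambda_*>\lambda_c$ and $s\equiv1$. We may assume $D^d\ge q$, so all tiles are occupied at time $0$. Fix $n$, and consider levels $0,\dots,n$ of the strip, writing $(z,l)$ for $(z\mathbf e,l)$. Following \cite{DDGHS}, call a block \emph{reachable} if it can be reached from the column $z=-1$ by steps of the following two types:
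\begin{itemize}
\item from $(z,l)$ to $(z+1,l)$, if the latter is bad;
\item from $(z,l)$ to $(z-1,l\pm1)$.
\end{itemize}
Let $F(l)$ be one plus the largest reachable $z$ at level $l$, so that $F(l)\ge0$. By Lemma~\ref{lem:paths}(ii),
\begin{equation}\label{eq:F}
\PP\big(F(l)>h_0\text{ for some }l\le n\big)\le(n+1)2^{-h_0},\qquad\PP(F(n)\ge2)\le\tfrac12 .
\end{equation}
If $F\le h_0$ at all levels, then no block $(F(l),l)$ is bad, and $|F(l+1)-F(l)|\le1$. By induction, $U_{F(l)\mathbf e}$ is occupied at time $l\tau$ for each $l\le n$.

Taking $n=\lfloor2^{h_0/2}\rfloor$ shows that absorption occurs by time $n\tau$ with probability at most $2^{1-h_0/2}$. As $h_0$ is comparable to $M$, this is the estimate on the torus in (b).

Next fix $n$ and take $M$ large. By \eqref{eq:F}, one of $U_0,U_{\mathbf e}$ is occupied at time $n\tau$ with probability at least $\frac13$. On that event, at each time in $[(n-1)\tau,n\tau]$ there is a turbulent site within distance $\tau$ of these tiles. Translation invariance gives $\inf_t\PP_{\mathbf 1}(S_0(t)=1)>0$ on $\Z^d$.

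Finally we show that absorption on the torus is certain. By Lemma~\ref{lem:drift} and Fatou's lemma, $\liminf_t\max_iN_i(t)<\infty$ almost surely. At each step, by Markov's inequality, the events $\sum_jY_{ij}\le0.98$ have conditional probability at least $\frac1{50}$, and they are conditionally independent over $i$. When they all occur, $\max_iN_i$ drops by the factor $0.98$ or becomes $1$.

Once $N\equiv1$, \eqref{eq:flip} and \eqref{eq:Vv} give absorption in one step if $|V_{i,t}|<w/4$ at the turbulent sites and $|V_{i,t}|>\frac14$ at the others. So the conditional probability of eventual absorption is bounded below by a positive decreasing function of $\max_iN_i(t)$. By L\'evy's zero-one law, absorption occurs almost surely. The proof of Theorem~\ref{mainthm} is complete.

\section{Invariant measures for Theorem~\ref{mainthm}}\label{s:measures}
Phases of a coupled map lattice are usually described by invariant probability measures whose finite dimensional marginals are absolutely continuous. We call such measures \emph{regular}. Let $\mathcal L=W_0^{\Z^d}$ be the laminar set.

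\begin{thm}\label{thm:measures}
Let $w$ and $\lambda$ be as in Theorem~\ref{mainthm}. For each $s$, every weak$^*$ limit point of the Ces\`aro averages of the laws of $x(t)$ under $\PP_s$ is regular. If $\lambda<\lambda_c$, all these measures are carried by $\mathcal L$. If $\lambda>\lambda_c$, there are two mutually singular regular measures, one carried by $\mathcal L$ and the other by its complement.
\end{thm}

\begin{proof}
By \eqref{eq:Zlength} and Lemma~\ref{lem:drift}, $\EE|I_i(t)|^{-2/3}\le C(w)$, uniformly in $i$, $t$ and $M$. Let $U$ be a finite set of sites, $E\subset\mathbb R^U$ a Borel set and $u>0$. Conditioning on the box gives
$$
\PP_s\big(x(t)|_U\in E\big)\le C(w)\,|U|\,u^{2/3}+u^{-|U|}\operatorname{Leb}(E).
$$
For open $E$ this bound passes to limit points, so their marginals are absolutely continuous. In particular they give measure zero to the points having a coordinate equal to $1$. Off this set, $T$ and the functions $S_i$ are continuous. Hence every limit point is invariant, and the averages of $\PP_s(S_i(t)=1)$ converge along the corresponding subsequence.

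If $\lambda<\lambda_c$, Theorem~\ref{mainthm}(a) shows that each limit point is carried by $\mathcal L$. If $\lambda>\lambda_c$, then $s\equiv0$ gives a regular measure on $\mathcal L$. By Theorem~\ref{mainthm}(b), $s\equiv1$ gives a regular measure $\mu$ with $\mu(\mathcal L)<1$. As $\mathcal L\subset T^{-1}\mathcal L$ and $\mu$ is invariant, these two sets differ by a $\mu$-null set. Conditioning $\mu$ on the complement of $\mathcal L$ therefore gives the second regular measure.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} J.-B. Bardet and G. Keller. Phase transitions in a piecewise expanding coupled map lattice with linear nearest neighbour coupling. \emph{Nonlinearity}, 19:2193--2210, 2006.
\bibitem{BG90} C. Bezuidenhout and G. Grimmett. The critical contact process dies out. \emph{Ann. Probab.}, 18:1462--1482, 1990.
\bibitem{BG91} C. Bezuidenhout and G. Grimmett. Exponential decay for subcritical contact and percolation processes. \emph{Ann. Probab.}, 19:984--1009, 1991.
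\bibitem{BD} M. Bramson and R. Durrett. A simple proof of the stability criterion of Gray and Griffeath. \emph{Probab. Theory Related Fields}, 80:293--298, 1988.
\bibitem{BS} L. A. Bunimovich and Ya. G. Sinai. Spacetime chaos in coupled map lattices. \emph{Nonlinearity}, 1:491--516, 1988.
\bibitem{CM} H. Chat\'e and P. Manneville. Spatio-temporal intermittency in coupled map lattices. \emph{Physica D}, 32:409--422, 1988.
\bibitem{Chernov} N. Chernov. Statistical properties of piecewise smooth hyperbolic systems in high dimensions. \emph{Discrete Contin. Dyn. Syst.}, 5:425--448, 1999.
\bibitem{CK} J. P. Crutchfield and K. Kaneko. Are attractors relevant to turbulence? \emph{Phys. Rev. Lett.}, 60:2715--2718, 1988.
\bibitem{dM} A. de Maere. Phase transition and correlation decay in coupled map lattices. \emph{Comm. Math. Phys.}, 297:229--264, 2010.
\bibitem{DDGHS} N. Dirr, P. W. Dondl, G. R. Grimmett, A. E. Holroyd and M. Scheutzow. Lipschitz percolation. \emph{Electron. Commun. Probab.}, 15:14--21, 2010.
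\bibitem{DW} D. Dolgopyat and P. Wright. The diffusion coefficient for piecewise expanding maps of the interval with metastable states. \emph{Stoch. Dyn.}, 12(1), 2012.
\bibitem{DG} R. Durrett and D. Griffeath. Contact processes in several dimensions. \emph{Z. Wahrsch. Verw. Gebiete}, 59:535--552, 1982.
\bibitem{GM} G. Gielis and R. S. MacKay. Coupled map lattices with phase transition. \emph{Nonlinearity}, 13:867--888, 2000.
\bibitem{GTP} C. Gonz\'alez-Tokman and J. Peters. Averaging for random metastable systems. \emph{Nonlinearity}, 38:105018, 2025.
\bibitem{GTQ} C. Gonz\'alez-Tokman and A. Quas. Lyapunov exponents for transfer operator cocycles of metastable maps: a quarantine approach. arXiv preprint, 2021.
\bibitem{GS} P. Grassberger and T. Schreiber. Phase transitions in coupled map lattices. \emph{Physica D}, 50:177--188, 1991.
\bibitem{KKN} G. Keller, M. K\"unzle and T. Nowicki. Some phase transitions in coupled map lattices. \emph{Physica D}, 59:39--51, 1992.
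\bibitem{KL} G. Keller and C. Liverani. Uniqueness of the SRB measure for piecewise expanding weakly coupled map lattices in any dimension. \emph{Comm. Math. Phys.}, 262:33--50, 2006.
\bibitem{Liggett} T. M. Liggett. \emph{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes}. Springer, 1999.
\bibitem{MV} D. Marcondes and S. Vaienti. Metastability of random maps: a resolvent approach. arXiv:2602.12400, 2026.
\bibitem{MH} J. Miller and D. A. Huse. Macroscopic equilibrium from microscopic irreversibility in a chaotic coupled-map lattice. \emph{Phys. Rev. E}, 48:2528--2535, 1993.
\bibitem{Pomeau} Y. Pomeau. Front motion, metastability and subcritical bifurcations in hydrodynamics. \emph{Physica D}, 23:3--11, 1986.
\bibitem{SJK} F. Schm\"user, W. Just and H. Kantz. On the relation between coupled map lattices and kinetic Ising models. \emph{Phys. Rev. E}, 61:3675--3684, 2000.
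\end{thebibliography}

\end{document}
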